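# The χ²-Method Is Tight Within 3 dB for Every Testing Problem in Gaussian Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper considers the problem of deciding which of two arbitrary sets contains a signal observed in Gaussian noise. Impossibility results for this problem are usually obtained by the $\chi^2$-method, also called the second moment method. Whether the resulting bound has the correct order has so far been checked one family of sets at a time, by constructing a matching test.

We prove that, with the best priors, the bound always has the correct order. The minimax risk is bounded from above and from below by explicit functions of the smallest $\chi^2$-divergence between mixtures. The two bounds are evaluated at signal-to-noise ratios (SNRs) that differ by a factor of $4$. Asymptotically, any factor larger than $2$ suffices, and no factor smaller than $2$ does. Nothing is assumed about the sets or the dimension.

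As a consequence, the SNR needed to detect a signal from an arbitrary set is determined, up to a universal constant, by a convex quadratic program. For symmetric combinatorial classes we obtain a closed formula. We also show that every absolutely continuous random shift of a Gaussian sequence has a square-integrable density, once the prior is reweighted and the SNR is lowered by any factor larger than $2$.

The proofs use a divergence form of the $\alpha$-I-MMSE relationship to show that the smallest Rényi divergence of order $\alpha$, evaluated at an SNR proportional to $1/\alpha$, is non-increasing in $\alpha$.

## I. Introduction

Let $\mathcal X_0,\mathcal X_1\subset\mathbb R^n$, and suppose that $\mathsf Y=x+\mathsf Z/\sqrt{\mathrm{snr}}$ is observed, where $\mathsf Z$ is standard Gaussian. Testing $x\in\mathcal X_0$ against $x\in\mathcal X_1$ includes nonparametric goodness-of-fit testing, sparse signal detection, and the detection of planted structures [1]–[4]. The standard way to show that no good test exists is the $\chi^2$-method, developed systematically by Ingster [1]. One places a prior on each set and shows that the two output distributions are close in $\chi^2$-divergence.

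This argument works in only one direction. The $\chi^2$-divergence can be made arbitrarily large by an event of negligible probability, so a large value does not provide a test. Two related questions have therefore remained open.

1. Does the $\chi^2$-method, with the best priors, always give the right order of the critical SNR?
2. Which property of a general set determines how strong its signals must be in order to be detected? For classes of subsets, this question was raised by Addario-Berry, Broutin, Devroye, and Lugosi [4].

This work answers both. Let $R(\mathrm{snr})$ be the minimax sum of the two error probabilities, and let $\chi^2_\star(\mathrm{snr})$ be the infimum of the $\chi^2$-divergence over pairs of priors. We show that, for all $n$, $\mathcal X_0$, and $\mathcal X_1$,

$$
\frac{1}{2\,\big(1+\chi^2_\star(\mathrm{snr})\big)}\;\le\;R(\mathrm{snr})\;\le\;\frac{1}{\sqrt{1+\chi^2_\star(\mathrm{snr}/4)}} .
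\tag{1}
$$

The left inequality is the classical method. The right inequality is, to our knowledge, new. When $\mathcal X_0=\{0\}$, the quantity $1+\chi_\star^2(\mathrm{snr})$ is the least energy of a probability measure on $\mathcal X_1$ for the kernel $e^{\mathrm{snr}\langle x,x'\rangle}$.

Our starting point is the $\alpha$-I-MMSE relationship of Milanian, Dytso, and Cardone [5]. It expresses the SNR derivative of a Rényi information measure as a mean-square error under an $\alpha$-tilted distribution. They also point out that the tilt changes the law of the input. We show that the same mean-square error controls the derivative in the *order* $\alpha$, up to a term that measures this change of input law. For a least favorable prior that term is zero, and the order can then be traded against the SNR.

### A. Literature Review

Minimax *estimation* in Gaussian noise has a general theory, in which the risk is determined by local metric entropy [6], [7]. Results on minimax *testing* concern particular geometries. They cover ellipsoids, $\ell_p$-bodies, and sparse vectors [1], [3], paths in graphs [8], convex cones [9], and orthosymmetric sets [10], [11]. For a general class of subsets, [4] gives a lower bound in terms of the overlap of two random members. It compares this bound, example by example, with the averaging test and the maximum test.

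The $\chi^2$-method is known to miss sharp constants, and these are often recovered by truncation or conditioning arguments tailored to the model [1], [12], [13]. General tightness results exist for other problems. A two-point $\chi^2$ bound is tight for estimating linear functionals [14], and the second moment method is tight for percolation on trees [15]. Neither applies to the present problem.

Several ingredients of our proof are known.

- The derivative of Rényi divergence along the heat flow appears in [16], [17]. At $\alpha=1$ it is Verdú's mismatched version [18] of the I-MMSE relationship [19]. We use it in the tilted estimation-theoretic form of [5].
- Moving an exponent along a flow with a logarithmic Sobolev inequality is Gross's method [20].
- The closest inequality that we know is due to Salez [21, Lemma 3]. For a diffusion started at a point, it bounds the varentropy by the entropy dissipation. It is the analogue of the case $\alpha=1$ of Lemma 4 below, with no prior involved.

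The new step is to remove the effect of the prior by optimizing it at each order.

In infinite dimensions, Shamov [22] identified absolutely continuous random shifts of a Gaussian measure with subcritical Gaussian multiplicative chaos [23]. He also derived moment bounds for the covariance kernel after an equivalent change of measure. Theorem 4 gives exponential moments with the optimal exponent.

### B. Outline and Main Contributions

- Section II introduces the divergences, the tilted distributions, and the minimax risk.
- Section III compares Rényi divergences of different orders.
  - Lemmas 3 and 4 treat the derivatives in the SNR and in the order.
  - Theorem 1 proves monotonicity on the whole range $\alpha\in(0,\infty)$.
- Section IV proves that the $\chi^2$-method is tight.
  - Theorem 2 contains (1).
  - Corollary 1 and Example 2 identify $2$ as the optimal asymptotic factor.
  - Corollaries 2 and 3 determine the critical SNR for arbitrary sets and for symmetric classes.
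- Section V considers a prescribed prior. Theorem 3 concerns relative entropy and mutual information, and Theorem 4 concerns random shifts.
- Section VI discusses remaining questions.

### C. Notation

Sans-serif letters denote random variables, and logarithms are natural. The Euclidean inner product and norm are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. We write $\mathcal P(\mathcal X)$ for the set of *finitely supported* probability measures on $\mathcal X$, and $\delta_x$ for the unit mass at $x$. The density of $\mathcal N(0,I_n/\mathrm{snr})$ is $\phi_{\mathrm{snr}}$. The sets $\mathcal X_0$ and $\mathcal X_1$ are always nonempty.

## II. Preliminaries, Gaussian Noise Channel, and Minimax Risk

### A. Rényi Measures

**Definition 1 (Rényi divergence).** For positive densities $p,q$ and $\alpha\in(0,1)\cup(1,\infty)$, let

$$
D_\alpha(p\|q)=\frac1{\alpha-1}\log\int p^\alpha q^{1-\alpha}.
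$$

Let $D_1=D$ be the relative entropy.

The divergence is non-decreasing in $\alpha$ [24], and $e^{D_2}=1+\chi^2$. Since $\min\{p,q\}\le p^\alpha q^{1-\alpha}$ for $\alpha\in(0,1)$, we have

$$
\int\min\{p,q\}\le e^{-(1-\alpha)D_\alpha(p\|q)},\qquad \alpha\in(0,1).
\tag{2}
$$

In the other direction,

$$
\int\min\{p,q\}\ge\max\Big\{\tfrac12e^{-D_2(p\|q)},\;1-\tfrac12\sqrt{e^{D_2(p\|q)}-1}\Big\}.
\tag{3}
$$

The first bound in (3) follows from $\int\min\{p,q\}\ge\frac12e^{-D(p\|q)}$ [2, Lemma 2.6]. The second follows from the Cauchy–Schwarz inequality.

**Lemma 1 (Gaussian logarithmic Sobolev inequality [20]).** Let $P=\mathcal N(x,I_n/\mathrm{snr})$, and let $Q$ be a probability measure with a smooth positive density $g$ with respect to $P$. Then,

$$
D(Q\|P)\le\frac1{2\,\mathrm{snr}}\int\|\nabla\log g\|^2\,\mathrm dQ .
$$

### B. Gaussian Noise Channel and Tilted Distributions

Consider the channel $\mathsf Y=\mathsf X+\mathsf Z/\sqrt{\mathrm{snr}}$, with $\mathsf Z\sim\mathcal N(0,I_n)$ independent of $\mathsf X$. For an input law $\nu\in\mathcal P(\mathbb R^n)$, the output density and the conditional mean are

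$$
f_\nu(y)=\sum_x\nu(x)\,\phi_{\mathrm{snr}}(y-x),\qquad m_\nu(y)=\mathbb E[\mathsf X\mid\mathsf Y=y].
$$

Given two input laws $\nu$ and $\mu$, set

$$
\ell=\log\frac{f_\nu}{f_\mu},\qquad \Delta_\alpha(\nu,\mu;\mathrm{snr})=D_\alpha(f_\nu\|f_\mu).
$$

Direct differentiation gives $\nabla\log f_\nu(y)=\mathrm{snr}\,(m_\nu(y)-y)$, and hence

$$
\nabla\ell=\mathrm{snr}\,(m_\nu-m_\mu).
\tag{4}
$$

**Definition 2 (Tilted pair).** For $\alpha>0$, let

$$
\Psi_x=\int\phi_{\mathrm{snr}}(y-x)\,e^{(\alpha-1)\ell(y)}\,\mathrm dy,\qquad
\Psi=\sum_x\nu(x)\Psi_x=\int f_\nu^\alpha f_\mu^{1-\alpha}.
$$

The pair $(\mathsf X_\alpha,\mathsf Y_\alpha)$ has the joint law

$$
\frac1\Psi\,\nu(x)\,\phi_{\mathrm{snr}}(y-x)\,e^{(\alpha-1)\ell(y)}\,\mathrm dy .
\tag{5}
$$

The law of the tilted input and the tilted mean-square mismatch are

$$
\nu_\alpha(x)=\nu(x)\frac{\Psi_x}{\Psi},\qquad
M_\alpha=\mathbb E\big[\|m_\nu(\mathsf Y_\alpha)-m_\mu(\mathsf Y_\alpha)\|^2\big].
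\tag{6}
$$

The tilt depends only on $y$, so $m_\nu$ remains the optimal estimator of $\mathsf X_\alpha$ from $\mathsf Y_\alpha$. Thus, $M_\alpha$ is the excess mean-square error incurred by using $m_\mu$ in its place.

**Remark 1 (Regularity).** Let the priors range over a fixed finite set, and let $(\alpha,\mathrm{snr})$ range over a compact subset of $(0,\infty)^2$. Then $|\log(f_\nu/\phi_{\mathrm{snr}})|$ and $|\log(f_\mu/\phi_{\mathrm{snr}})|$ are at most $C(1+\|y\|)$, uniformly. Their derivatives in $y$ and $\mathrm{snr}$ grow at most polynomially. This justifies each differentiation under the integral sign and each integration by parts below. Together with the identity

$$
\Delta_\alpha=\int_0^1\mathbb E\big[\ell(\mathsf Y_{1+u(\alpha-1)})\big]\,\mathrm du,
$$

it also shows that $\Delta_\alpha$ is jointly continuous in $(\alpha,\mathrm{snr},\nu)$, including at $\alpha=1$.

### C. Minimax Risk

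**Definition 3.** Let $\mathbb E_x$ denote expectation when the input is $x$. The minimax risk and the least divergence of order $\alpha$ are

$$
R(\mathrm{snr})=\inf_{\psi}\Big\{\sup_{x\in\mathcal X_0}\mathbb E_x[\psi(\mathsf Y)]+\sup_{x\in\mathcal X_1}\mathbb E_x[1-\psi(\mathsf Y)]\Big\},
$$

$$
\Delta^\star_\alpha(\mathrm{snr})=\inf_{\mu\in\mathcal P(\mathcal X_0),\ \nu\in\mathcal P(\mathcal X_1)}\Delta_\alpha(\nu,\mu;\mathrm{snr}),
$$

where $\psi$ ranges over measurable functions from $\mathbb R^n$ to $[0,1]$. In the notation of (1), $e^{\Delta_2^\star}=1+\chi^2_\star$.

**Lemma 2 (Le Cam [25]).** It holds that

$$
R(\mathrm{snr})=\sup_{\mu\in\mathcal P(\mathcal X_0),\ \nu\in\mathcal P(\mathcal X_1)}\int\min\{f_\mu,f_\nu\}.
$$

*Proof.* The tests form a convex, weak-$*$ compact subset of $L^\infty(\mathbb R^n)$. The quantity $\int\psi f_\mu+\int(1-\psi)f_\nu$ is affine and weak-$*$ continuous in $\psi$, and it is affine in $(\mu,\nu)$. The minimax theorem therefore allows the infimum and the supremum to be exchanged. For fixed priors, the infimum over $\psi$ is $\int\min\{f_\mu,f_\nu\}$. ∎

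## III. Rényi Divergence Across Orders and SNRs

### A. Derivative in the SNR

The first lemma is the divergence form of the $\alpha$-I-MMSE relationship.

**Lemma 3.** For $\mu,\nu\in\mathcal P(\mathbb R^n)$ and $\alpha\in(0,1)\cup(1,\infty)$,

$$
\frac{\partial}{\partial\,\mathrm{snr}}\Delta_\alpha(\nu,\mu;\mathrm{snr})=\frac\alpha2\,M_\alpha .
$$

*Proof.* See Appendix A. ∎

### B. Derivative in the Order

**Lemma 4.** For $\mu,\nu\in\mathcal P(\mathbb R^n)$ and $\alpha\in(0,1)\cup(1,\infty)$,

$$
\frac{\partial}{\partial\alpha}\Delta_\alpha(\nu,\mu;\mathrm{snr})\le\frac{\mathrm{snr}}2\,M_\alpha+\frac{D(\nu_\alpha\|\nu)}{(\alpha-1)^2}.
$$

*Proof.* See Appendix B. ∎

Along the curves on which $\alpha\cdot\mathrm{snr}$ is constant, the two mean-square terms cancel.

**Proposition 1.** Fix $s>0$ and $\mu,\nu\in\mathcal P(\mathbb R^n)$. For $\alpha\in(0,1)\cup(1,\infty)$,

$$
\frac{\mathrm d}{\mathrm d\alpha}\,\Delta_\alpha\Big(\nu,\mu;\frac s\alpha\Big)\le\frac{D(\nu_\alpha\|\nu)}{(\alpha-1)^2},
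\tag{7}
$$

where $\nu_\alpha$ is computed at $\mathrm{snr}=s/\alpha$.

*Proof.* Along the curve, $\mathrm d\,\mathrm{snr}/\mathrm d\alpha=-\mathrm{snr}/\alpha$. By Lemma 3, the change in the SNR contributes $-\mathrm{snr}\,M_\alpha/2$ to the total derivative. Adding the bound of Lemma 4 gives (7). ∎

### C. Monotonicity of the Least Divergence

**Theorem 1.** Fix $s>0$ and sets $\mathcal X_0,\mathcal X_1\subset\mathbb R^n$. For each $\mu\in\mathcal P(\mathbb R^n)$, the function

$$
\alpha\mapsto\inf_{\nu\in\mathcal P(\mathcal X_1)}\Delta_\alpha\Big(\nu,\mu;\frac s\alpha\Big)
\tag{8}
$$

is non-increasing on $(0,\infty)$. Consequently, so is $\alpha\mapsto\Delta^\star_\alpha(s/\alpha)$.

*Proof.* An infimum of non-increasing functions is non-increasing. The second claim therefore follows from the first, and it suffices to prove the first for finite $\mathcal X_1$.

Denote the function in (8) by $G$. By Remark 1 and the compactness of the simplex $\mathcal P(\mathcal X_1)$, the infimum is attained and $G$ is continuous on $(0,\infty)$.

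Fix $\alpha\ne1$ and a minimizer $\nu$ at this order. Since $\Delta_\alpha=(\alpha-1)^{-1}\log\Psi$, the prior $\nu$ minimizes $\Psi$ if $\alpha>1$ and maximizes it if $\alpha<1$. For $x$ in the support of $\nu$,

$$
\frac{\partial\Psi}{\partial\nu(x)}=\alpha\int\phi_{\mathrm{snr}}(y-x)\,f_\nu^{\alpha-1}(y)\,f_\mu^{1-\alpha}(y)\,\mathrm dy=\alpha\,\Psi_x .
\tag{9}
$$

A small amount of mass can be moved in either direction between any two points of the support. Optimality thus forces $\Psi_x$ to be constant on the support. Its $\nu$-average is $\Psi$, so (6) gives

$$
\nu_\alpha=\nu .
$$

The right-hand side of (7) therefore vanishes at this order. Using the same $\nu$ as a competitor at the order $\alpha+h$, we obtain

$$
\limsup_{h\downarrow0}\frac{G(\alpha+h)-G(\alpha)}h\le\frac{\mathrm d}{\mathrm d\alpha}\,\Delta_\alpha\Big(\nu,\mu;\frac s\alpha\Big)\le0 .
$$

A continuous function on an interval is non-increasing if its upper right Dini derivative is nowhere positive. Hence $G$ is non-increasing on $(0,1)$ and on $(1,\infty)$. Continuity at $\alpha=1$ joins the two intervals. ∎

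**Remark 2.** The prior must be allowed to change with the order. Take $\mu=\delta_0$ and $\nu=(1-\varepsilon)\delta_0+\varepsilon\delta_x$. The outputs are within $\varepsilon$ in total variation at every SNR. However, $e^{\Delta_2}\ge\varepsilon^2e^{\mathrm{snr}\|x\|^2}$, which is unbounded in $x$ at every SNR.

For a fixed prior and $\mu=\delta_0$, hypercontractivity [20] does compare two orders $1<\alpha<\beta$. It requires the SNR ratio $(\beta-1)/(\alpha-1)$, which diverges as $\alpha\downarrow1$. Theorem 1 requires only the ratio $\beta/\alpha$, and it reaches the orders below one, which are those that govern testing.

## IV. Tightness of the χ²-Method

### A. Arbitrary Hypotheses

**Theorem 2.** For all $n$, all $\mathcal X_0,\mathcal X_1\subset\mathbb R^n$, and all $\mathrm{snr}>0$,

$$
R(\mathrm{snr})\ge\max\Big\{\tfrac12e^{-\Delta_2^\star(\mathrm{snr})},\;1-\tfrac12\sqrt{e^{\Delta_2^\star(\mathrm{snr})}-1}\Big\}.
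\tag{10}
$$

Moreover, for every $\alpha\in(0,1)$,

$$
R(\mathrm{snr})\le\exp\Big(-(1-\alpha)\,\Delta_2^\star\Big(\frac{\alpha\,\mathrm{snr}}2\Big)\Big).
\tag{11}
$$

The choice $\alpha=1/2$ gives (1).

*Proof.* The classical bound (10) follows from Lemma 2 and (3).

For (11), Lemma 2 and (2) give $R(\mathrm{snr})\le e^{-(1-\alpha)\Delta^\star_\alpha(\mathrm{snr})}$. Theorem 1, applied with $s=\alpha\,\mathrm{snr}$ to the orders $\alpha$ and $2$, gives $\Delta_\alpha^\star(\mathrm{snr})\ge\Delta_2^\star(\alpha\,\mathrm{snr}/2)$. ∎

Thus, whenever no pair of priors makes the $\chi^2$-method work, a good test exists at a comparable SNR. The next corollary states this for sequences of problems, in which the sets, the dimension, and the SNR may all vary.

**Corollary 1.** Fix $c>2$. Along any sequence of testing problems,

$$
\Delta_2^\star(\mathrm{snr}/c)\to\infty\ \Longrightarrow\ R(\mathrm{snr})\to0\ \Longrightarrow\ \Delta_2^\star(\mathrm{snr})\to\infty,
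$$

$$
\Delta_2^\star(\mathrm{snr})\to0\ \Longrightarrow\ R(\mathrm{snr})\to1\ \Longrightarrow\ \Delta_2^\star(\mathrm{snr}/c)\to0 .
$$

*Proof.* Apply (10), and apply (11) with $\alpha=2/c$. ∎

**Example 1.** Let the two sets be single points at distance $d$. Then $\Delta^\star_\alpha(\mathrm{snr})=\alpha\,\mathrm{snr}\,d^2/2$, so the function in Theorem 1 is constant. The upper bound in (1) equals $e^{-\mathrm{snr}\,d^2/8}$. It has the same exponent as the true risk $2\,\mathbb P[\mathcal N(0,1)>d\sqrt{\mathrm{snr}}/2]$.

### B. Signal Detection

For the rest of this section, let $\mathcal X_0=\{0\}$. The likelihood ratio of a prior $\nu$ is

$$
L_\nu(y)=\int e^{\mathrm{snr}\,(\langle x,y\rangle-\|x\|^2/2)}\,\mathrm d\nu(x).
$$

A Gaussian integration gives

$$
\mathbb E_0[L_\nu L_{\nu'}]=\iint e^{\mathrm{snr}\langle x,x'\rangle}\,\mathrm d\nu(x)\,\mathrm d\nu'(x').
\tag{12}
$$

Hence $e^{\Delta_2^\star(\mathrm{snr})}$ equals the least energy

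$$
\mathcal E(\mathrm{snr})=\inf_{\nu\in\mathcal P(\mathcal X_1)}\sum_{x,x'}\nu(x)\nu(x')\,e^{\mathrm{snr}\langle x,x'\rangle}.
\tag{13}
$$

By (12), the objective is a convex quadratic form in $\nu$. It depends only on the inner products between signals.

**Corollary 2.** For an arbitrary $\mathcal X_1\subset\mathbb R^n$, let

$$
\mathrm{snr}^\star=\inf\{s>0:R(s)\le1/3\},\qquad \mathrm{snr}_{\mathcal E}=\inf\{s>0:\mathcal E(s)\ge e\},
$$

with $\inf\emptyset=\infty$. Then,

$$
\mathrm{snr}_{\mathcal E}\le\mathrm{snr}^\star\le9\,\mathrm{snr}_{\mathcal E}.
$$

*Proof.* If $s<\mathrm{snr}_{\mathcal E}$, then (10) gives $R(s)\ge1-\frac12\sqrt{e-1}>1/3$.

Now suppose that $\mathcal E(s)\ge e$. Jensen's inequality, applied to each prior in (13), gives $\mathcal E(ks)\ge\mathcal E(s)^k$ for $k\ge1$. By (1),

$$
R(9s)\le\mathcal E(9s/4)^{-1/2}\le e^{-9/8}<1/3 .
$$

Taking the infimum over such $s$ completes the proof. ∎

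Observing $N$ independent samples at unit SNR is equivalent to observing one sample at $\mathrm{snr}=N$. Corollary 2 therefore also determines the order of the sample complexity.

**Example 2 (The factor 2 is optimal).** Let $\mathcal X_1$ be the standard basis of $\mathbb R^n$. The energy of $\nu$ at SNR $s$ is $1+(e^s-1)\sum_x\nu(x)^2$, so

$$
\mathcal E(s)=1+\frac{e^s-1}n .
$$

Take $\mathrm{snr}=\kappa\log n$ with $\kappa\in(1,2)$. It is classical that detection is impossible in this range, and we include the short argument.

Under the null, the likelihood ratio $L$ of the uniform prior is the average of $n$ independent copies of $\mathsf W=e^{\sqrt{\mathrm{snr}}\,\mathsf Z_1-\mathrm{snr}/2}$. The von Bahr–Esseen inequality [26] states that $\mathbb E|\sum_i\xi_i|^p\le2\sum_i\mathbb E|\xi_i|^p$ for independent centered variables and $p\in[1,2]$. Also, $\mathbb E|\mathsf W-1|^p\le2e^{p(p-1)\mathrm{snr}/2}$. For $p\in(1,2/\kappa)$, we obtain

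$$
\mathbb E_0|L-1|^p\le4\,n^{-(p-1)(1-p\kappa/2)}\to0 .
\tag{14}
$$

Hence $R(\mathrm{snr})\to1$.

Given $c\in[1,2)$, choose $\kappa\in(c,2)$. Then $\Delta_2^\star(\mathrm{snr}/c)\to\infty$ while $R(\mathrm{snr})\to1$. Both implications of Corollary 1 that involve $c$ therefore fail for every $c<2$.

### C. Symmetric Combinatorial Classes

Following [4], let $\mathcal C$ be a class of $K$-element subsets of $\{1,\dots,n\}$, with $K\ge1$. Let $\mathcal X_1$ consist of their indicator vectors. Let $\mathsf S,\mathsf S'$ be independent and uniform on $\mathcal C$, and put $\mathsf N=|\mathsf S\cap\mathsf S'|$.

We assume that the law of $|S\cap\mathsf S'|$ is the same for every $S\in\mathcal C$. This holds whenever a group of coordinate permutations acts transitively on $\mathcal C$. An example is the class of all copies of an arbitrary graph among the edges of a complete graph. Let $\bar R$ be the Bayes risk under the uniform prior.

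**Corollary 3.** Under this assumption,

$$
\frac1{2\,\mathbb E[e^{\mathrm{snr}\,\mathsf N}]}\le\bar R(\mathrm{snr})\le R(\mathrm{snr})\le\frac1{\sqrt{\mathbb E[e^{\mathrm{snr}\,\mathsf N/4}]}} .
\tag{15}
$$

Moreover,

$$
\frac25\,\lambda\le\mathrm{snr}^\star\le9\lambda,\qquad\text{where}\quad
\lambda=\min_{1\le j\le K}\frac1j\log\frac{e}{\mathbb P[\mathsf N\ge j]} .
\tag{16}
$$

*Proof.* Let $u$ be the uniform prior. By (12) and the assumption, $\mathbb E_0[L_\nu L_u]=\mathbb E_0[L_u^2]$ for every prior $\nu$. The Cauchy–Schwarz inequality then gives $\mathbb E_0[L_\nu^2]\ge\mathbb E_0[L_u^2]$. Thus $\mathcal E(s)=\mathbb E[e^{s\mathsf N}]$, and (15) follows from (3) and (1).

For (16), let $j$ attain the minimum. Then $\mathcal E(\lambda)\ge e^{\lambda j}\,\mathbb P[\mathsf N\ge j]=e$, so $\mathrm{snr}_{\mathcal E}\le\lambda$.

On the other hand, $\mathbb P[\mathsf N\ge t]\le e^{1-\lambda t}$ for all $t>0$. Hence $\lambda\mathsf N-1$ is stochastically dominated by a standard exponential variable. For $s\le2\lambda/5$, this gives

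$$
\mathcal E(s)\le\frac{e^{2/5}}{1-2/5}<e,
$$

so $\mathrm{snr}_{\mathcal E}\ge2\lambda/5$. Corollary 2 now gives (16). ∎

The overlap lower bound of [4] is therefore of the correct order for every such class.

## V. Prescribed Priors

In Bayesian problems the prior is given, and Remark 2 shows that its own second moment can be misleading. We now show that reweighting the prior is enough to correct this.

### A. Relative Entropy and Mutual Information

For $\pi,\mu\in\mathcal P(\mathbb R^n)$, define the penalized second moment

$$
\Gamma(\mathrm{snr})=\min_{\nu\in\mathcal P(\operatorname{supp}\pi)}\big\{\Delta_2(\nu,\mu;\mathrm{snr})+2D(\pi\|\nu)\big\}.
$$

**Theorem 3.** For all $\pi,\mu\in\mathcal P(\mathbb R^n)$ and $\mathrm{snr}>0$,

$$
\Gamma(\mathrm{snr}/2)\le\Delta_1(\pi,\mu;\mathrm{snr})\le\Gamma(\mathrm{snr}).
$$

*Proof.* See Appendix C. ∎

For $\mu=\delta_0$ and $\mathsf X\sim\pi$, the middle term equals $\frac{\mathrm{snr}}2\mathbb E\|\mathsf X\|^2-I(\mathsf X;\mathsf Y)$. The gap between mutual information and this linear upper bound is thus determined within 3 dB by the second moments in (12), for every finite constellation.

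### B. Random Shifts of a Gaussian Sequence

Let $\pi$ be any Borel probability measure on $\mathbb R^{\mathbb N}$, and let $\mathsf X\sim\pi$. Let $\mathsf Z$ be an independent sequence of independent standard Gaussian variables. We call $\pi$ *admissible at* $\mathrm{snr}$ if the law of $\mathsf X+\mathsf Z/\sqrt{\mathrm{snr}}$ is absolutely continuous with respect to the law of $\mathsf Z/\sqrt{\mathrm{snr}}$.

For a finite measure $\nu$ on $\mathbb R^{\mathbb N}$, define

$$
\mathcal E_n(\nu;s)=\iint\exp\Big(s\sum_{i\le n}x_ix_i'\Big)\mathrm d\nu(x)\,\mathrm d\nu(x'),\qquad
\mathcal E_\infty(\nu;s)=\sup_n\mathcal E_n(\nu;s).
$$

**Theorem 4.** The following statements hold.

1. If $\mathcal E_\infty(\nu;\mathrm{snr})<\infty$ for some probability measure $\nu$ equivalent to $\pi$, then $\pi$ is admissible at $\mathrm{snr}$.
2. If $\pi$ is admissible at $\mathrm{snr}$, then for every $s\in(0,\mathrm{snr}/2)$ there is a probability measure $\nu$ equivalent to $\pi$ with $\mathcal E_\infty(\nu;s)<\infty$.
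3. The constant $1/2$ in the second statement cannot be increased.

*Proof.* See Appendix D. ∎

**Remark 3.** The first statement is the classical $L^2$ criterion, and the second is its converse up to the optimal constant. By [22], admissibility is equivalent to the existence of a subcritical multiplicative chaos over $\pi$ for the field $x\mapsto\sqrt{\mathrm{snr}}\sum_ix_i\mathsf Z_i$.

For logarithmically correlated fields in dimension $d$, the subcritical phase ends at the parameter $\sqrt{2d}$, and the $L^2$ phase ends at $\sqrt d$ [23]. Theorem 4 shows that, once the base measure may be reweighted, no covariance kernel produces a ratio larger than $\sqrt2$.

## VI. Conclusions and Future Directions

We have shown that the least $\chi^2$-divergence determines the difficulty of every testing problem in Gaussian noise, with an asymptotic loss of at most 3 dB. The reason is that one tilted mean-square error controls the dependence of Rényi divergence on both the SNR and the order. Several questions remain.

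First, our tests come from the minimax theorem, and we make no claim about their computational cost. It would be useful to build an explicit test from the minimizer in (13).

Second, Example 2 attains the full 3 dB loss, whereas some spiked matrix models lose nothing [13]. We do not know a general criterion that separates these cases.

Finally, the cancellation in Proposition 1 relies on the Gaussian law. An analogue for Poisson or Bernoulli observations would bear on distribution testing and on planted subgraph problems.

## Appendix A: Proof of Lemma 3

Put $t=1/\mathrm{snr}$, and write $\nabla^2$ for the Laplacian. Both $f_\nu$ and $f_\mu$ satisfy $\partial_tf=\frac12\nabla^2f$. For $g=f_\nu^\alpha f_\mu^{1-\alpha}$, it follows that

$$
\frac{\partial_tg}g=\frac12\Big(\alpha\frac{\nabla^2f_\nu}{f_\nu}+(1-\alpha)\frac{\nabla^2f_\mu}{f_\mu}\Big).
$$

Applying the identity $\nabla^2f/f=\nabla^2\log f+\|\nabla\log f\|^2$ to $g$, $f_\nu$, and $f_\mu$ gives

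$$
\frac{\nabla^2g}g=\alpha\frac{\nabla^2f_\nu}{f_\nu}+(1-\alpha)\frac{\nabla^2f_\mu}{f_\mu}+\alpha(\alpha-1)\|\nabla\ell\|^2 .
$$

Therefore,

$$
\partial_tg=\frac12\nabla^2g-\frac{\alpha(\alpha-1)}2\,g\,\|\nabla\ell\|^2 .
$$

The Laplacian integrates to zero, and $g/\Psi$ is the density of $\mathsf Y_\alpha$. Hence,

$$
\partial_t\Delta_\alpha=\frac{\partial_t\Psi}{(\alpha-1)\Psi}=-\frac\alpha2\,\mathbb E\|\nabla\ell(\mathsf Y_\alpha)\|^2=-\frac\alpha2\,\mathrm{snr}^2M_\alpha,
$$

where the last step uses (4). The lemma follows from $\mathrm dt/\mathrm d\,\mathrm{snr}=-1/\mathrm{snr}^2$. ∎

## Appendix B: Proof of Lemma 4

Since $\Psi=\int f_\nu\,e^{(\alpha-1)\ell}$, we have $\partial_\alpha\log\Psi=\mathbb E[\ell(\mathsf Y_\alpha)]$. Let $P_{\mathsf X,\mathsf Y}$ be the untilted joint law with input $\nu$. Then,

$$
\begin{aligned}
(\alpha-1)^2\,\partial_\alpha\Delta_\alpha
&=(\alpha-1)\,\mathbb E[\ell(\mathsf Y_\alpha)]-\log\Psi\\
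&=D\big(P_{\mathsf X_\alpha,\mathsf Y_\alpha}\,\|\,P_{\mathsf X,\mathsf Y}\big)\\
&=D(\nu_\alpha\|\nu)+\sum_x\nu_\alpha(x)\,D\big(P_{\mathsf Y_\alpha|\mathsf X_\alpha=x}\,\|\,\mathcal N(x,I_n/\mathrm{snr})\big).
\end{aligned}
\tag{17}
$$

The second equality follows from (5), and the third is the chain rule for relative entropy.

The conditional law $P_{\mathsf Y_\alpha|\mathsf X_\alpha=x}$ has density $e^{(\alpha-1)\ell}/\Psi_x$ with respect to $\mathcal N(x,I_n/\mathrm{snr})$. By Lemma 1 and (4), the sum in (17) is at most

$$
\frac{(\alpha-1)^2}{2\,\mathrm{snr}}\,\mathbb E\|\nabla\ell(\mathsf Y_\alpha)\|^2=(\alpha-1)^2\,\frac{\mathrm{snr}}2\,M_\alpha .
$$

Dividing by $(\alpha-1)^2$ proves the lemma. ∎

## Appendix C: Proof of Theorem 3

*Upper bound.* Let $\nu$ have the same support as $\pi$. By Jensen's inequality,

$$
\int f_\pi\log\frac{f_\nu^2}{f_\pi f_\mu}\le\log\int\frac{f_\nu^2}{f_\mu}=D_2(f_\nu\|f_\mu).
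$$

The left-hand side equals $D(f_\pi\|f_\mu)-2D(f_\pi\|f_\nu)$. By data processing, $D(f_\pi\|f_\nu)\le D(\pi\|\nu)$. Minimizing over $\nu$ gives the upper bound.

*Lower bound.* Fix $s>0$. For $\alpha>1$, define

$$
G(\alpha)=\min_{\nu\in\mathcal P(\operatorname{supp}\pi)}\Big\{\Delta_\alpha\Big(\nu,\mu;\frac s\alpha\Big)+\frac\alpha{\alpha-1}D(\pi\|\nu)\Big\}.
$$

The first term is non-negative and continuous, and the penalty tends to infinity at the boundary of the simplex. Thus, locally uniformly in $\alpha$, the minimizers lie in a compact subset of the relative interior. In particular, $G$ is continuous.

Let $\nu$ be a minimizer. By (9), the Lagrange condition states that

$$
\frac{\Psi_x}\Psi-\frac{\pi(x)}{\nu(x)}
$$

does not depend on $x$. Its $\nu$-average is zero, so it vanishes. By (6), this means that $\nu_\alpha=\pi$.

The derivative of $\alpha/(\alpha-1)$ is $-1/(\alpha-1)^2$. Keeping $\nu$ fixed and applying Proposition 1, we obtain

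$$
\limsup_{h\downarrow0}\frac{G(\alpha+h)-G(\alpha)}h\le\frac{D(\pi\|\nu)}{(\alpha-1)^2}-\frac{D(\pi\|\nu)}{(\alpha-1)^2}=0 .
$$

Hence $G$ is non-increasing. For $\alpha\in(1,2)$, the competitor $\nu=\pi$ gives

$$
\Gamma(s/2)=G(2)\le G(\alpha)\le\Delta_\alpha(\pi,\mu;s/\alpha).
$$

By Remark 1, the right-hand side tends to $\Delta_1(\pi,\mu;s)$ as $\alpha\downarrow1$. ∎

## Appendix D: Proof of Theorem 4

For a finite measure $\nu$, let $L_{\nu,n}$ be the function $L_\nu$ formed from the first $n$ coordinates at SNR $s$. Under the null law, $(L_{\nu,n})_n$ is a non-negative martingale whose mean is the total mass of $\nu$. By (12), $\mathcal E_n(\nu;s)=\mathbb E_0[L_{\nu,n}^2]$. Three facts follow:

- $\mathcal E_n$ is non-decreasing in $n$;
- $\sqrt{\mathcal E_\infty}$ is positively homogeneous and countably subadditive in $\nu$;
- $\sqrt{\mathcal E_\infty(\nu;s)}$ is at least the total mass of $\nu$.

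**First statement.** At $s=\mathrm{snr}$, the martingale $L_{\nu,n}$ is bounded in $L^2$, so $\nu$ is admissible. An event of null probability zero then has probability zero under $\nu$-almost every input. The same holds under $\pi$-almost every input, so $\pi$ is admissible.

**Second statement.** Fix $s\in(0,\mathrm{snr}/2)$ and put $\alpha=2s/\mathrm{snr}\in(0,1)$. Conditioning a prior on a set of positive measure preserves admissibility.

*Step 1: reduction.* It suffices to show that every admissible $\pi$ has a probability density $w$ with $\mathcal E_\infty(w\pi;s)<\infty$.

To see this, consider the sets $\{w>0\}$ arising from such densities. They are closed under countable unions, because $\sum_kc_kw_k$ has finite energy when the constants $c_k>0$ decrease fast enough. One of these sets, say $A$, therefore has maximal $\pi$-measure. If $\pi(A)<1$, applying the claim to $\pi(\cdot\mid A^c)$ produces a set of larger measure. Thus $\pi(A)=1$, and the corresponding measure $w\pi$ is equivalent to $\pi$.

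Choose $b_i$ with $\pi(|x_i|>b_i)\le2^{-i-1}$. After conditioning, we may assume that $|x_i|\le b_i$ for all $i$, almost surely. The kernel defining $\mathcal E_n$ is then bounded for each $n$.

*Step 2: a constrained minimum.* The set

$$
\mathcal W=\Big\{w:\ 0\le w\le2,\ \int w\,\mathrm d\pi=1\Big\}
$$

is convex and weakly compact in $L^2(\pi)$. The map $w\mapsto\mathcal E_n(w\pi;s)$ is convex and continuous, and hence weakly lower semicontinuous. Let $w_n$ minimize it over $\mathcal W$, and let $E_n$ be the minimum. The sequence $E_n$ is non-decreasing.

Suppose that $E_n\le E<\infty$ for all $n$. Let $w\in\mathcal W$ be the weak limit of a subsequence $w_{n_k}$. For each $m$,

$$
\mathcal E_m(w\pi;s)\le\liminf_k\mathcal E_m(w_{n_k}\pi;s)\le\liminf_kE_{n_k}\le E .
$$

This is the claim of Step 1. It remains to rule out $E_n\to\infty$.

*Step 3: large energy gives a test.* For $x\in\mathbb R^n$, define

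$$
U_n(x)=\int\exp\Big(s\sum_{i\le n}x_ix_i'\Big)w_n(x')\,\mathrm d\pi(x'),\qquad
\mathcal B_n=\{x\in\mathbb R^n:U_n(x)\ge E_n\}.
$$

We also regard $U_n$ as a function on $\mathbb R^{\mathbb N}$, and $\mathcal B_n$ as a cylinder set. Optimality of $w_n$ gives

$$
\int U_nw\,\mathrm d\pi\ge E_n\qquad\text{for all }w\in\mathcal W .
$$

It follows that $\pi(\mathcal B_n)>1/2$. Otherwise, the normalized indicator of the complement of $\mathcal B_n$ would belong to $\mathcal W$ and violate this inequality.

Let $\rho\in\mathcal P(\mathcal B_n)$. By (12) and the Cauchy–Schwarz inequality,

$$
E_n\le\int U_n\,\mathrm d\rho\le\sqrt{\mathcal E_n(\rho;s)\,E_n}.
$$

Thus, the problem of testing $\{0\}$ against $\mathcal B_n$ satisfies $\Delta_2^\star(s)\ge\log E_n$. By (11), its minimax risk at $\mathrm{snr}$ is at most $E_n^{-(1-\alpha)}$.

If $E_n\to\infty$, there are tests $\psi_n$ with $\mathbb E_0[\psi_n]\to0$ and $\inf_{x\in\mathcal B_n}\mathbb E_x[\psi_n]\to1$. Since $\pi(\mathcal B_n)>1/2$,

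$$
\liminf_n\int\mathbb E_x[\psi_n]\,\mathrm d\pi(x)\ge\frac12 .
$$

This contradicts absolute continuity, which forces the integral to tend to zero.

**Third statement.** Split the coordinates into blocks of lengths $n_k=2^k$, $k\ge1$. Under $\pi$, let the blocks be independent, with block $k$ equal to $\sqrt{\log n_k}$ times a uniformly chosen basis vector.

For $\mathrm{snr}\in(1,2)$, the bound (14) shows that the block likelihood ratios $L^{(k)}$ satisfy $\sum_k\mathbb E_0|L^{(k)}-1|<\infty$. They are independent with mean one, so their partial products converge in $L^1$. Hence $\pi$ is admissible at $\mathrm{snr}$.

Now let $\nu\ll\pi$ be any probability measure. Two independent samples from $\nu$ agree in block $k$ with probability at least $1/n_k$, and all their coordinates are non-negative. Therefore $\mathcal E_\infty(\nu;s)\ge n_k^{s-1}$ for every $k$, so $\mathcal E_\infty(\nu;s)=\infty$ when $s>1$. Letting $\mathrm{snr}\uparrow2$ rules out every constant larger than $1/2$. ∎
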